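\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate,1]{label={\arabic*.}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\pair}[1]{\left\langle #1\right\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nm}{N}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\title{The spectral gap of metaplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $n$-fold metaplectic cover of a Chevalley group splits at the complex places, so it places no local restriction on the archimedean components of its automorphic representations.
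We show that on $SL(r)$ over a totally complex field, none of these components is further from tempered than the theta representation of Kazhdan and Patterson.
This determines the spectral gap for all $n$ and $r$, with no condition on the ramification.
For the remaining groups, apart from $E_8$, $F_4$ and $G_2$, we obtain the corresponding bound up to a factor of $4$.
We deduce a sharp analog of Selberg's $\frac{3}{16}$ theorem for the non-congruence subgroups of $SL(r,\OO)$, $r\ge3$, and cancellation in smooth sums of metaplectic Kloosterman sums of every rank.
\end{abstract}

\maketitle

\section{Introduction}

Selberg \cite{Sel} showed that the non-zero Laplace eigenvalues of a congruence quotient of the upper half-plane are at least $\frac{3}{16}$, and that no positive lower bound holds for all subgroups of finite index in $SL(2,\Z)$.
Over a totally complex number field $F$, with ring of integers $\OO$, there is a distinguished class of non-congruence subgroups.
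If $F$ contains the group $\mu_n$ of $n$-th roots of unity, Kubota \cite{Kub} found that the $n$-th power residue symbol defines a character of a congruence subgroup of $SL(2,\OO)$.
The forms transforming by this character include a theta function with an exceptional eigenvalue, and Flicker's correspondence \cite{Fl} implies that no other form is further from the tempered spectrum.
The theta function is responsible for the bias in cubic exponential sums found by Livn\'e and Patterson \cite{LP}.

Kubota's character was extended to $SL(r)$ by Bass, Milnor and Serre \cite{BMS}, and to all simply connected Chevalley groups by Matsumoto \cite{Mat}.
The associated forms generate the genuine automorphic representations of an $n$-fold cover, and the Ramanujan-Selberg problem asks how far from tempered their archimedean components can be.
We measure this by the exponent $\nu$, the real part of the Langlands parameter, which is $0$ for a tempered representation and the half-sum of positive roots $\rho$ for the trivial one.
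Write $\nu\preceq\lambda$ when $\nu$ lies in the convex hull of the Weyl orbit of $\lambda$.

\begin{thm}
\label{thm:Main}
Let $F$ be a totally complex number field containing $\mu_n$, and let $\Pi$ be a genuine unitary automorphic representation of the $n$-fold cover of $SL(r,\A)$.
Then at every archimedean place $v$,
\[ \nu(\Pi_v)\preceq\frac{\rho}{n}. \]
\end{thm}
The theta representation \cite[Chapter II]{KP} is square-integrable and has exponent exactly $\rho/n$, so the theorem is best possible for every $n$ and $r$.
For $n\ge3$, any field containing $\mu_n$ is totally complex.

The local theory gives nothing that improves with $n$, since the cover splits over $SL(r,\C)$.
One expects Theorem \ref{thm:Main} from a Shimura correspondence, which should multiply exponents by $n$.
For $r\ge3$, such correspondences were obtained by Flicker and Kazhdan \cite{FK} for representations with suitable local components, and by Mezo \cite{Mez} under coprimality hypotheses on $n$.
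Where they apply they give more information than we do, but the proof below uses neither a lifting nor a trace formula.

Outside type $A$, the double cover of $Sp(2r)$ is accessible through the theta correspondence \cite{GI}, but for covers of large degree we know of no earlier bound that improves with $n$.
In this generality $\rho/n$ is replaced by a vector $\rho_n$, defined in Section \ref{sect:Results}, which equals $\rho/n$ when the group is simply laced or $(n,6)=1$.
\begin{thm}
\label{thm:General}
Let $G$ be a split, simple, simply connected group, not of type $E_8$, $F_4$ or $G_2$.
With $F$ as above, every genuine unitary automorphic representation $\Pi$ of the $n$-fold cover of $G(\A)$ satisfies $\nu(\Pi_v)\preceq4\rho_n$ at every archimedean place.
\end{thm}
So the genuine spectrum approaches the tempered spectrum as $n\to\infty$, uniformly in the field and the level.

In higher rank, the congruence subgroup theorem turns Theorem \ref{thm:Main} into a statement about all subgroups of finite index.
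Let $X$ be the symmetric space of $SL(r,F\otimes\R)$ and $\lambda_0$ the bottom of the spectrum of the Laplacian on $L^2(X)$.
\begin{thm}
\label{thm:Noncong}
Let $F$ be totally complex and $r\ge3$.
Suppose $\Gamma$ has finite index in $SL(r,\OO)$, and let $\Gamma'$ be the smallest congruence subgroup containing $\Gamma$.
Then the spectrum of the Laplacian on the orthogonal complement of $L^2(\Gamma'\backslash X)$ in $L^2(\Gamma\backslash X)$ is contained in $[\frac34\lambda_0,\infty)$.
For each $F$ and $r$, there is some $\Gamma$ for which $\frac34\lambda_0$ is an eigenvalue on this complement.
\end{thm}
For comparison, Selberg's $\frac{3}{16}$ is $\frac34\lambda_0$ for the upper half-plane.

Our second application concerns the long-element Kloosterman sums $S_\kappa(\psi',\psi;c)$ formed with the Kubota character $\kappa$ of the $n$-fold cover of $SL(r)$.
Here the moduli $c=(c_1,\ldots,c_{r-1})$ are non-zero elements of $\OO$; see Section \ref{sect:Results} for the definition.
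Let $\Nm$ denote the norm on $F\otimes\R$.
\begin{thm}
\label{thm:Kloos}
Let $f$ be smooth and compactly supported on $((F\otimes\R)^\times)^{r-1}$.
Suppose $C_0=C_r=1$, and $C_1,\ldots,C_{r-1}\in F\otimes\R$ are real and positive with $C_i^2\ge C_{i-1}C_{i+1}$ at each archimedean place.
Then
\[ \sum_c\frac{S_\kappa(\psi',\psi;c)}{\Nm(c_1\cdots c_{r-1})}f\left(\frac{c_1}{C_1},\ldots,\frac{c_{r-1}}{C_{r-1}}\right)\ll_{\kappa,\psi',\psi,f,\varepsilon}\Nm(C_1\cdots C_{r-1})^{\frac1n+\varepsilon}. \]
\end{thm}
Square-root cancellation in each Kloosterman sum would only give the exponent $\frac12$, so for $n\ge3$ this is stronger than anything such a bound could provide.
Higher-rank sums over the moduli were first considered for $SL(3,\Z)$, by Bump, Friedberg and Goldfeld \cite{BFG}, and cancellation in that case was obtained by Buttcane \cite{But}.

The proof of Theorem \ref{thm:Main} starts from the finite places, where the cover does impose a restriction: Savin's description of the Iwahori-Hecke algebra \cite{Sav} forces an unramified unitary representation to have exponent $\preceq\rho_n$.
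We carry this information to infinity by means of Eisenstein series.
A large archimedean exponent produces a pole of an Eisenstein series on a larger group, and the residue has to be unitary at every place.
The method goes back to Langlands \cite{Lan}.
We also use the positivity argument of Jacquet and Shalika \cite{JS}, the role of archimedean poles in the work of Luo, Rudnick and Sarnak \cite{LRS}, and Kim's idea \cite{Kim} of testing residues against the local unitary dual.
On a cover, the Satake parameters of a cusp form can be far larger than the Jacquet-Shalika bound allows, and the sharp result comes from the inequality of Proposition \ref{prop:Segments}, together with a separate treatment of the extreme case.

We do not expect the constant $4$ in Theorem \ref{thm:General} to be optimal.
The three excluded types are those which do not occur in a proper Levi subgroup, and the method says nothing about their cusp forms.
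We also do not treat real places, which can occur only for $n\le2$.

\section{Results}
\label{sect:Results}

\subsection{Covers and exponents}
Throughout, $F$ is totally complex and contains $\mu_n$.
For a split, simple, simply connected group $H$, let $\wt{H}(\A)$ be Matsumoto's central extension of $H(\A)$ by $\mu_n$.
It splits canonically over $H(F)$, over unipotent subgroups, over $H(F_v)$ for $v\mid\infty$, and over $H(\OO_p)$ for all but finitely many finite places $p\nmid 2n$, which we call good.
A standard Levi subgroup $M$ of $H$ inherits a cover $\wt{M}$.
In particular, we regard $GL(r)$ as the Levi subgroup $\{\diag(g,\det g^{-1})\}$ of $SL(r+1)$.

All representations of covers are genuine, meaning that $\mu_n$ acts by a given faithful character, and cuspidal representations are irreducible and unitary.
A unitary automorphic representation is an irreducible unitarizable subquotient of a representation induced from $\tau\otimes\abs{\lambda}$, where $\tau$ is cuspidal on some $\wt{M}(\A)$ and $\lambda\in X^*(M)\otimes\R$.
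The genuine part of $L^2(H(F)\backslash\wt{H}(\A))$ decomposes over such representations \cite[VI.2]{MW}.

Let $T$ be the standard maximal torus and $W_M$ the Weyl group of $M$.
For a root $\beta$, set $n_\beta=n/(n,m_\beta)$, where $m_\beta$ is the squared length of a long root divided by that of $\beta$.
The vectors $\beta/n_\beta$ form a root system, with coroots $n_\beta\beta^\vee$ and the same Weyl group.
Define
\begin{equation}
\label{eq:Zonotope}
\rho_n^M=\frac12\sum_{\beta}\frac{\beta}{n_\beta},\qquad Z_M=\{\nu\mid\nu\preceq\rho_n^M\}=\sum_{\beta}\left[-\tfrac12,\tfrac12\right]\frac{\beta}{n_\beta},
\end{equation}
where the sums run over the positive roots of $M$ and $\preceq$ refers to $W_M$.
The last equality is the standard description of this polytope as a sum of line segments.
We write $\rho_n$ when $M$ is the whole group.

At an archimedean place, an irreducible admissible representation of $M(F_v)$ is the subquotient containing the lowest $K$-type of a principal series $I(\chi)$, for a character $\chi$ of $T(F_v)$ which is unique up to $W_M$; see \cite{Duf}.
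At a good place, an unramified irreducible representation of $\wt{M}(F_v)$ is the spherical subquotient of the principal series attached to an unramified character $\chi$ of the center of $\wt{T}(F_v)$, again unique up to $W_M$.
In both cases the exponent $\nu\in X^*(T)\otimes\R$ is defined by $\abs{\chi(t)}=\abs{t^\nu}_v$, with $\abs{t}_v=t\bar t$ on $\C$.

At a good place, let $\varpi$ be a uniformizer and $q$ the order of the residue field.
Using Steinberg's lifts $h_\beta(t)$ of $\beta^\vee(t)$, set
\[ a_\beta=\chi(h_\beta(\varpi^{n_\beta})),\qquad\text{so that}\qquad\abs{a_\beta}=q^{-n_\beta\pair{\nu,\beta^\vee}}. \]
For $M=GL(r)$, write $a_i$ for the value at the root $e_i-e_{r+1}$.
Since Hilbert symbols are trivial on $n$-th powers, we have $a_{e_i-e_j}=a_i/a_j$.
We call $a_1,\ldots,a_r$ the parameters of the representation; they satisfy $\abs{a_i}=q^{-n\nu_i}$.

\subsection{Cusp forms on $GL(r)$}
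By a segment, we mean a finite arithmetic progression of real numbers with difference $1$ and midpoint in $(-\frac12,\frac12)$.
We will see in Proposition \ref{prop:Local} that for an unramified unitary representation of $\wt{GL}(r)$, the coordinates of $n\nu$ form a union of segments.
The main step towards Theorem \ref{thm:Main} is the following more precise bound for cusp forms.
\begin{thm}
\label{thm:Cusp}
Let $\pi$ be a cuspidal representation of $\wt{GL}(r,\A)$, and let $d$ be the largest integer such that $n\nu(\pi_p)$ is a union of $d$ segments for infinitely many $p$.
\begin{enumerate}
\item At every archimedean place, and at all but finitely many finite places,
\[ \max_i\abs{\nu_i(\pi_v)}\le\frac{r}{2nd}. \]
\item If $d=1$ and $v\mid\infty$, then $n\nu(\pi_v)=\frac12(w\rho+w'\rho)$ for some permutations $w,w'$.
\end{enumerate}
\end{thm}
For instance, if $\pi$ is tempered at infinitely many places, then $d=r$ and the bound is $\frac{1}{2n}$.

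\subsection{The Kloosterman sums}
Let $G$ be as in Theorem \ref{thm:General} and $G_\infty=G(F\otimes\R)$.
Fix an open subgroup $K_f$ of $G(\widehat{\OO})$ together with a splitting of the cover over it, and set $\Gamma=G(F)\cap K_f$.
The two splittings of $\Gamma$ differ by the Kubota character $\kappa$.
By strong approximation, the $K_f$-fixed vectors in the genuine part of $L^2(G(F)\backslash\wt{G}(\A))$ form the space $L^2(\Gamma\backslash G_\infty,\kappa)$ of functions with $\Phi(\gamma g)=\kappa(\gamma)\Phi(g)$.

Let $U$ and $U'$ be the standard maximal unipotent subgroup of $G_\infty$ and its opposite.
Choose unitary characters $\psi$ and $\psi'$ of these which agree with $\kappa$ on $\Gamma_U=\Gamma\cap U$ and $\Gamma_{U'}=\Gamma\cap U'$.
We identify a tuple $c=(c_i)$ with the element $\prod_i\alpha_i^\vee(c_i)$ of $T$, where the $\alpha_i$ are the simple roots, and define
\[ S_\kappa(\psi',\psi;c)=\sum_{\substack{\gamma\in\Gamma_{U'}\backslash(\Gamma\cap U'cU)/\Gamma_U\\ \gamma=u'cu}}\overline{\kappa(\gamma)}\,\psi'(u')\psi(u). \]
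Put $\theta=1$ if $G$ is of type $A$ and $\theta=4$ otherwise.
We will show that for $C$ in the closed positive Weyl chamber of $G_\infty$,
\begin{equation}
\label{eq:KloosGeneral}
\sum_c\frac{S_\kappa(\psi',\psi;c)}{\prod_i\Nm(c_i)}f(cC^{-1})\ll\prod_i\Nm(C_i)^{\theta/n_{\alpha_i}+\varepsilon}.
\end{equation}
Theorem \ref{thm:Kloos} is the case $G=SL(r)$.

\section{Unramified unitary representations}

\begin{prop}
\label{prop:Local}
Let $p$ be good, and let $\pi$ be an unramified irreducible unitary representation of $\wt{M}(F_p)$ with exponent $\nu$.
\begin{enumerate}
\item We have $\nu\in Z_M$.
\item If $M=GL(r)$, then the parameters are permuted by $a\mapsto1/\bar a$, and the coordinates of $n\nu$ form a union of segments.
If there is only one segment, then the parameters may be ordered so that $a_i/a_j=q^{j-i}$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Y'$ be the lattice spanned by the $n_\beta\beta^\vee$, as $\beta$ runs over the roots of $H$.
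The elements $h_\beta(\varpi^{n_\beta})$ generate a Weyl-stable subgroup of the center of $\wt{T}(F_p)$ which projects isomorphically to $\varpi^{Y'}$.
For $w\in W_M$ and $y\in Y'$, let $T_w$ and $T_y$ be the elements of the genuine Iwahori-Hecke algebra of $\wt{M}(F_p)$ supported on the corresponding double cosets, with value $1$ at the chosen lifts.
Set $\Theta_y=q^{-\ell(y)/2}T_y$ for dominant $y$, where $\ell$ is the length function, and extend this multiplicatively to $Y'$.

Let $M'$ be the split linear group with cocharacter lattice $Y'$ and roots $\beta/n_\beta$, for $\beta$ a root of $M$.
By Savin's theorem \cite{Sav} (see \cite{McN,GG} for general covers), the $T_w$ and $\Theta_y$ satisfy Bernstein's presentation of the Iwahori-Hecke algebra $\mathcal{H}'$ of $M'(F_p)$.
The center of $\mathcal{H}'$ acts on the Iwahori-fixed vectors of $\pi$ through the Weyl orbit of $\chi|_{Y'}$.

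This identification respects the adjoint.
Indeed, in both algebras $T_w^*=T_{w^{-1}}$ and $T_y^*=T_{-y}$.
If $y$ is dominant and $w_0$ is the long element of $W_M$, then $T_{w_0}T_{-y}=T_{-w_0y}T_{w_0}$, because lengths add in both products.
So $\Theta_y^*=T_{w_0}^{-1}\Theta_{-w_0y}T_{w_0}$ in both algebras.
It follows that the irreducible spherical $\mathcal{H}'$-module with parameter $\chi|_{Y'}$ is unitary.

On a unitary module, the Iwahori-Matsumoto generators of $\mathcal{H}'$ have norm at most $q$, being self-adjoint with eigenvalues in $\{q,-1\}$, and the elements of length zero have norm $1$.
So the spherical function of $M'(F_p)$ with parameter $\chi|_{Y'}$ is bounded.
By Macdonald's criterion \cite[Chapter 4]{Mac}, its exponent is then $\preceq$ the half-sum of the positive roots of $M'$, which is part 1.

If $M=GL(r)$, then $M'=GL(r)$, and the Satake parameters of the module are the $a_i$.
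By Barbasch and Moy \cite{BM}, an Iwahori-spherical representation is unitary when its Hecke module is.
By Tadi\'c \cite{Tad}, a spherical unitary representation of $GL(r,F_p)$ is induced from characters $\eta\circ\det$ of blocks $GL(k)$, and from pairs $(\eta\abs{\cdot}^{\pm z})\circ\det$ on blocks of equal size, with $\eta$ unramified and unitary and $0<z<\frac12$.
Each block contributes one segment, and part 2 follows.
\end{proof}

The next inequality limits the position of a pole in terms of the number of segments.
\begin{prop}
\label{prop:Segments}
Let $A=-A$ be a multiset of $r$ real numbers which is a union of $d$ segments, and let $s>0$.
If $B=(A+\frac s2)\cup(A-\frac s2)$ is also a union of segments, then $s\le r/d$.
\end{prop}
\begin{proof}
Let $m_A(y)$ be the number of $x\in A$ with $\abs{x-y}<\frac12$, so that $\int_\R m_A=r$.
Away from finitely many points, a segment with $k$ terms and midpoint $z$ contributes the characteristic function of $(z-\frac k2,z+\frac k2)$, and this interval contains $0$.
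Hence $m_A=d$ near $0$, and for the same reason, $m_B$ is non-decreasing for $y<0$ and non-increasing for $y>0$.
Now
\[ m_B(y)=m_A(y-\tfrac s2)+m_A(y+\tfrac s2) \]
is at least $d$ near $\pm\frac s2$, and therefore on the whole interval between these points.
Integrating over that interval gives $ds\le\int_{-s}^sm_A\le r$.
\end{proof}

\section{Eisenstein series}

\subsection{The constant term}
Let $L$ be $H$ or one of its standard Levi subgroups, and let $P$ be a standard maximal parabolic subgroup of $L$ with Levi subgroup $M$.
Let $\Sigma$ be the set of roots in the unipotent radical of $P$.
Fix $\xi\in X^*(M)\otimes\R$ in the span of the roots of $L$, with $\pair{\xi,\beta^\vee}>0$ for $\beta\in\Sigma$.

Let $\tau$ be a cuspidal representation of $\wt{M}(\A)$, and let $S$ be a finite set of places outside of which every place is good and $\tau$ is unramified.
For $v\mid\infty$, write the character attached to $\tau_v$ as
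\[ \chi_v(\beta^\vee(t))=\abs{t}_v^{z_{v,\beta}}(t/\abs{t})^{\ell_{v,\beta}},\qquad z_{v,\beta}\in\C,\quad\ell_{v,\beta}\in\Z. \]
For large $\Re(s)$, define
\begin{align}
\label{eq:cS}
c^S(s)&=\prod_{p\notin S}\prod_{\beta\in\Sigma}\frac{1-a_\beta(\tau_p)\,q^{-1-sn_\beta\pair{\xi,\beta^\vee}}}{1-a_\beta(\tau_p)\,q^{-sn_\beta\pair{\xi,\beta^\vee}}},\\
\label{eq:Lambda}
\Lambda(s)&=c^S(s)\prod_{v\mid\infty}\prod_{\beta\in\Sigma}\left(z_{v,\beta}+s\pair{\xi,\beta^\vee}+\tfrac12\abs{\ell_{v,\beta}}\right)^{-1}.
\end{align}

\begin{prop}
\label{prop:Eis}
The function $\Lambda(s)$ has meromorphic continuation to $\C$.
If it has a pole at $s_1$ with $\Re(s_1)>0$, then for every $p\notin S$, there is an unramified irreducible unitary representation of $\wt{L}(F_p)$ with exponent $\nu(\tau_p)+\Re(s_1)\xi$.
\end{prop}
\begin{proof}
Let $\mathcal{M}(s)=\bigotimes_v\mathcal{M}_v(s)$ be the standard intertwining operator on the representation induced from $\tau\otimes\abs{\xi}^s$.
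We apply it to a flat section $\phi=\bigotimes_v\phi_v$, chosen as follows.

For $p\notin S$, take the spherical vector.
The Gindikin-Karpelevich formula for covers \cite{McN,Gao} says that $\mathcal{M}_p(s)$ sends it to the spherical vector times the local factor of \eqref{eq:cS}.

For finite $v\in S$, take $\phi_v$ supported on $\wt{P}(F_v)w^{-1}U_0$ and right $U_0$-invariant, where $w$ is the Weyl element defining $\mathcal{M}_v(s)$ and $U_0$ is a small compact open subgroup of the domain of integration.
Then $(\mathcal{M}_v(s)\phi_v)(1)$ is a non-zero vector independent of $s$.

For $v\mid\infty$, choose $\chi_v$ in its orbit so that $\tau_v$ embeds in its principal series on $M(F_v)$.
Since $\tau_v$ contains the lowest $K$-type for $M$, Frobenius reciprocity shows that the induced representation contains the lowest $K$-type of $I(\chi_v\abs{\xi}^s)$, and we take $\phi_v$ in this $K$-type.
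There the operator acts by a non-zero constant times the factor at $v$ in \eqref{eq:Lambda}; see \cite{Duf}.

Thus $\Lambda(s)$ is the value of a fixed linear functional on $\mathcal{M}(s)\phi$.
We now use the theory of Eisenstein series on covering groups \cite[IV.1, IV.3]{MW}: The function $\mathcal{M}(s)\phi$ is meromorphic, each of its poles in $\Re(s)>0$ is a simple pole of the Eisenstein series, and the residue is square-integrable modulo the center.
This residue generates a unitary representation which is unramified outside $S$, with the stated exponents.
\end{proof}

\subsection{Cusp forms on Levi subgroups}
We need two ways of constructing $\tau$.
\begin{prop}
\label{prop:Derived}
Let $G$ be a simple factor of the derived group of $M$, and let $v\mid\infty$.
For each cuspidal $\tau$ on $\wt{M}(\A)$, there is a cuspidal $\pi$ on $\wt{G}(\A)$ such that $\tau_v|_{G(F_v)}$ is a multiple of $\pi_v$.
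If $G$ is the whole derived group, then for each $\pi$ there is such a $\tau$.
\end{prop}
\begin{proof}
The restriction of a cusp form to $\wt{G}(\A)$ is a cusp form, and this gives the first statement.
For the second, the maps $\phi\mapsto(g\mapsto\phi(gm))$ express the cuspidal subspace of $L^2(M(F)\backslash\wt{M}(\A))$ as a direct integral, over $m\in M(F)G(\A)\backslash M(\A)$, of copies of the cuspidal subspace for $G$.
The group $M(\C)$ acts on $G(\C)$ by inner automorphisms, so each copy contains $\pi_v$.
On the other hand, the same space is a direct integral of twists of countably many cuspidal $\tau$ by characters trivial on $G$.
So one of these $\tau$ contains $\pi_v$.
\end{proof}

The blocks of $GL(r)\times GL(r)$ do not commute in the cover, so there is no literal tensor product $\pi\otimes\pi$.
The following is a weak form of Takeda's metaplectic tensor product \cite{Tak}, for which we give a direct proof.
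\begin{prop}
\label{prop:Tensor}
Let $\pi$ be cuspidal on $\wt{GL}(r,\A)$, and let $M=GL(r)\times GL(r)\subset GL(2r)$.
There is a cuspidal $\tau$ on $\wt{M}(\A)$ such that $\tau_v\cong\pi_v\otimes\pi_v$ for $v\mid\infty$, and for all but finitely many $p$, the parameters of $\tau_p$ on each block are those of $\pi_p$.
\end{prop}
\begin{proof}
Let $N=\prod'_vN_v\subset M(\A)$ be the subgroup on which both determinants are $n$-th powers.
It contains $M(F\otimes\R)$.
The commutator between the two blocks is a bicharacter with values in $\mu_n$, so it factors through the determinants and is trivial on $N$.
Hence for $\phi_1,\phi_2\in\pi$, the product $\Phi(g_1g_2)=\phi_1(g_1)\phi_2(g_2)$ is a cusp form on $(M(F)\cap N)\backslash\wt{N}$.
Fix a non-zero such $\Phi$.

Choose a compact open subgroup $K_1\subset M(\A_f)$, split in the cover, such that $K_1\cap N$ fixes $\Phi$.
The elements of $F^\times$ with all valuations divisible by $n$ form a finite group modulo $n$-th powers.
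So after shrinking $K_1$ at finitely many places, we may assume $M(F)\cap NK_1\subset N$.
Then $\gamma xk\mapsto\Phi(x)$ is well-defined on the open subgroup $M(F)\wt{N}K_1$, and its extension by zero is a cusp form on $\wt{M}(\A)$.
This extension lies in a finite sum of cuspidal representations, one of which, say $\tau$, contains a form whose restriction to $\wt{N}$ is not orthogonal to $\Phi$.
Consequently, there is a non-zero $\wt{N}_v$-invariant sesquilinear pairing between $\tau_v$ and $\pi_v\otimes\pi_v$ at every place.

For $v\mid\infty$, we have $N_v=M(F_v)$, and we are done.
At a good place where $\pi$ and $\tau$ are unramified, $N_p$ is normal of finite index, so the two representations of $\wt{N}_p$ are semisimple and share a constituent.
The constituents of $\tau_p$ are conjugate under $T(F_p)$, so each of them has a non-zero Jacquet module with respect to the Borel subgroup.
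The elements $h_\beta(\varpi^n)$ belong to $\wt{N}_p$, and their joint eigenvalues on this Jacquet module give the parameters on both sides, up to permutation within the blocks.
\end{proof}

\section{The proof of Theorem \ref{thm:Cusp}}

\subsection{The first pole}
Take $\tau$ from Proposition \ref{prop:Tensor}, with $S$ containing the exceptional places.
Let $L=GL(2r)$ and $\abs{\xi}=\abs{\det g_1/\det g_2}^{1/2n}$.
By Proposition \ref{prop:Local}, we have $c^S(s)=D(s)/D(s+1)$, where
\[ D(s)=\prod_{p\notin S}\prod_{i,j}(1-a_i\bar a_jq^{-s})^{-1}=\exp\sum_{p\notin S}\sum_{k\ge1}\frac{\abs{a_1^k+\cdots+a_r^k}^2}{kq^{ks}}, \]
and the $a_i$ are the parameters of $\pi_p$.
The Dirichlet series $D$ and $\log D$ have non-negative coefficients and the same abscissa of convergence $\sigma<\infty$.
In particular, $D$ has no zeros or poles on $\Re(s)>\sigma$.
Convergence of the sum over $k$ for a single $p$ gives
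\begin{equation}
\label{eq:FiniteBound}
2n\max_i\abs{\nu_i(\pi_p)}\le\sigma,\qquad p\notin S.
\end{equation}
The identity $D(s)=c^S(s)D(s+1)$ continues $D$ meromorphically past $\sigma$.
By Landau's theorem, $D$ has a pole at $\sigma$, and therefore so does $c^S$.

For $v\mid\infty$, let $\pi_v$ correspond to the characters $\abs{t}_v^{z_i}(t/\abs{t})^{\ell_i}$, $i=1,\ldots,r$.
The factor at $v$ in \eqref{eq:Lambda} is
\begin{equation}
\label{eq:ArchFactor}
\prod_{i,j}\left(\frac sn+z_i-z_j+\tfrac12\abs{\ell_i-\ell_j}\right)^{-1}.
\end{equation}
Since $\pi_v$ is unitary, for each $j$ there is an $i$ with $(z_i,\ell_i)=(-\bar z_j,\ell_j)$.
So \eqref{eq:ArchFactor} has a pole at $s=2n\max_i\abs{\nu_i(\pi_v)}$, and it has no zeros.

Let $s_1$ be the largest of these points, over all $v\mid\infty$, and $\sigma$.
Then $\Lambda$ has a pole at $s_1$: Either $s_1=\sigma$ and $c^S$ has a pole, or $s_1>\sigma$, in which case $c^S(s_1)\ne0$ and an archimedean factor has a pole.

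Choose $p\notin S$ such that $A=n\nu(\pi_p)$ is a union of $d$ segments.
If $s_1>0$, then Propositions \ref{prop:Eis} and \ref{prop:Local} show that $(A+\frac{s_1}{2})\cup(A-\frac{s_1}{2})$ is a union of segments, and Proposition \ref{prop:Segments} gives $s_1\le r/d$.
Together with \eqref{eq:FiniteBound}, this proves part 1.

\subsection{The case of one segment}
Suppose $d=1$.
After enlarging $S$, we have $a_i/a_j=q^{j-i}$ for all $p\notin S$, so
\[ c^S(s)=\prod_{i,j}\frac{\zeta_F^S(s+i-j)}{\zeta_F^S(1+s+i-j)}, \]
with $\zeta_F^S$ the partial Dedekind zeta function.
If $F$ has $r_2$ archimedean places, the functional equation of $\zeta_F$ shows that
\[ \frac{\zeta_F(t)\zeta_F(-t)}{\zeta_F(1+t)\zeta_F(1-t)} \]
is a non-zero constant times $t^{2r_2}$.

The composition of $\mathcal{M}(s)$ with the intertwining operator in the opposite direction is the identity \cite[IV.1.10]{MW}.
Apply this to the pure tensor in the proof of Proposition \ref{prop:Eis}, so that each local composition multiplies $\phi_v$ by a scalar.
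At a finite place of $S$, this scalar is a rational function of $q^{-s/2n}$, by the rationality of the local intertwining operators \cite{Li}.
The other places contribute a constant times $\Lambda(s)\Lambda(-s)$.
For $v\mid\infty$, put $u_{v,i}^\pm=n(z_i\pm\frac12\ell_i)$, and pair the factor $(i,j)$ of \eqref{eq:ArchFactor} at $s$ with the factor $(j,i)$ at $-s$.
We find that
\[ Q(s)=\prod_{i,j}(s+i-j)^{2r_2}\prod_{v\mid\infty}\prod_{\pm}\prod_{i,j}\left(s+u_{v,i}^\pm-u_{v,j}^\pm\right)^{-1} \]
is a finite product of rational functions of the $q^{-s/2n}$.

Such a product has the form $Ce^{as}(1+O(e^{-bs}))$ with $b>0$, as $s\to+\infty$.
But $Q$ is a rational function of $s$ which tends to $1$.
So $Q-1$ decays exponentially, and therefore $Q=1$.

Hence the differences $u_{v,i}^\pm-u_{v,j}^\pm$ are the numbers $i-j$, each repeated $2r_2$ times.
The terms $i=j$ already account for all of the zeros, so each vector $u_v^\pm$ has $r$ distinct coordinates, whose differences are integers of size at most $r-1$.
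Thus $u_v^\pm$ is a permutation of $\rho$ plus a constant vector.
This constant is imaginary, since $\pi_v$ has unitary central character.
As $n\nu(\pi_v)=\frac12\Re(u_v^++u_v^-)$, this proves part 2.

\section{The proof of Theorems \ref{thm:Main} and \ref{thm:General}}
We must show $\nu(\Pi_v)\in\theta Z_G$, where $\theta=1$ in type $A$ and $\theta=4$ otherwise.

\subsection{Cusp forms in type $A$}
By Proposition \ref{prop:Derived}, we may replace a cuspidal representation of $\wt{SL}(r,\A)$ by one of $\wt{GL}(r,\A)$.
If $d=1$, part 2 of Theorem \ref{thm:Cusp} gives $n\nu\preceq\rho$.
If $d\ge2$, the coordinates of $n\nu$ have size at most $r/4$ and add up to zero, so the sum of any $j$ of them is at most
\[ \frac r4\min(j,r-j)\le\frac{j(r-j)}{2}. \]
The right-hand side is the sum of the $j$ largest coordinates of $\rho$, so again $n\nu\preceq\rho$.

\subsection{Cusp forms in the other types}
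Realize $G$ as the derived group of a maximal Levi subgroup $M$ of $H$, according to
\[ B_l\subset B_{l+1},\qquad C_l\subset C_{l+1},\qquad D_l\subset D_{l+1},\qquad E_6\subset E_7,\qquad E_7\subset E_8. \]
The long roots of $G$ are long in $H$, so the cover of $H$ restricts to that of $G$.
The additional simple root $\alpha_0$ is joined by a single bond to one simple root of $G$.
Hence, on the span of the roots of $G$, the functional $\omega=-n_{\alpha_0}\alpha_0^\vee$ is the corresponding fundamental coweight of the root system $\{\beta/n_\beta\}$.

Let $\pi$ be cuspidal on $\wt{G}(\A)$ with $\nu=\nu(\pi_v)$, and take $\tau$ from Proposition \ref{prop:Derived}.
Let $L=H$, let $\xi$ be the fundamental weight of $\alpha_0$, and define $s_0>0$ by $\rho_n^H=\rho_n^M+s_0\xi$.
For $\beta\in\Sigma$ and $w\in W_M$, the root $w^{-1}\beta$ is positive, so
\[ n_\beta\pair{w\rho_n^M+s_0\xi,\beta^\vee}=\pair{\rho_n^H,n_\beta w^{-1}\beta^\vee}\ge1. \]
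Since $\nu(\tau_p)\in Z_M$, the product \eqref{eq:cS} converges absolutely on $\Re(s)>s_0$ and has no zeros there.
Moreover, $\Lambda$ has no poles there.
Indeed, a pole at $s_1$ would give $\nu(\tau_p)+\Re(s_1)\xi\in Z_H$ by Propositions \ref{prop:Eis} and \ref{prop:Local}, and pairing with the fundamental coweight of $\alpha_0$ gives $\Re(s_1)\le s_0$.
So the archimedean factors of \eqref{eq:Lambda} have no poles on $\Re(s)>s_0$.

Now fix $\beta\in W_M\alpha_0$, so that $\pair{\xi,\beta^\vee}=1$.
Any character of the unit circle in $F_v^\times$ extends to a unitary Hecke character $\eta$.
Replacing $\tau$ by its twist by a suitable $\eta\circ\xi$, we may assume $\ell_{v,\beta}=0$, without changing any exponent.
We conclude that $-\pair{\nu,\beta^\vee}\le s_0$.
We have $n_{\alpha_0}s_0=\pair{\rho_n^M,\omega}+1$, and $-\nu\in W_M\nu$ by unitarity, so
\begin{equation}
\label{eq:OmegaBound}
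\abs{\pair{\nu,w\omega}}\le\pair{\rho_n,\omega}+1,\qquad w\in W_G.
\end{equation}

In the classical types, use the standard coordinates for the root system $\{\beta/n_\beta\}$.
The coordinates of $\rho_n$ form a decreasing arithmetic progression of non-negative numbers, starting at $b=\pair{\rho_n,\omega}\ge1$, so the first $j$ of them add up to at least $jb/2$.
By \eqref{eq:OmegaBound}, each coordinate of $\nu$ has size at most $2b$, and it follows that $\nu\preceq4\rho_n$.

In types $E_6$ and $E_7$, we have $\pair{\rho_n,\omega}=8$ and $\frac{27}{2}$, and the Coxeter number $h$ is $12$ and $18$, respectively.
Each $n\beta^\vee$ is a difference of two elements of $W_G\omega$, so \eqref{eq:OmegaBound} gives $\abs{\pair{\nu,n\beta^\vee}}\le2h$.
Comparing the identity
\[ \nu=\frac1h\sum_{\beta>0}\pair{\nu,n\beta^\vee}\frac\beta n \]
with \eqref{eq:Zonotope}, we again have $\nu\in4Z_G$.

\subsection{The remaining spectrum}
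Let $\Pi$ be a unitary subquotient of the representation induced from $\tau\otimes\abs{\lambda}$, where now $M$ is a Levi subgroup of $G$.
The simple factors of $M$ are of the types already treated, and they are of type $A$ if $G$ is.
On each of them, $\tau$ is genuine for Matsumoto's cover of degree $n_\beta$, where $\beta$ is a long root of that factor.
By Proposition \ref{prop:Derived} and the cuspidal case, $\nu(\tau_v)\in\theta Z_M$.

At an unramified place, Proposition \ref{prop:Local} gives $\nu(\tau_p)\in Z_M$ and $\nu(\tau_p)+\lambda\in Z_G$.
By \eqref{eq:Zonotope}, we may write $Z_G=Z_M+Z'$, where $Z'$ is the sum over the positive roots outside $M$.
The set $Z'$ is convex and $W_M$-stable and contains $0$.
Averaging over $W_M$ annihilates $Z_M$ and fixes $\lambda$, so $\lambda\in Z'$.
Therefore
\[ \nu(\tau_v)+\lambda\in\theta Z_M+Z'\subset\theta Z_G. \]
Finally, $\Pi_v$ is a subquotient of a principal series whose inducing character has real part $\nu(\tau_v)+\lambda$, and the exponent of any such subquotient is $\preceq\nu(\tau_v)+\lambda$; see \cite[IV.4]{BW}.
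This completes the proof of Theorems \ref{thm:Main} and \ref{thm:General}.

\section{The proof of Theorem \ref{thm:Noncong}}
Let $m$ be the number of roots of unity in $F$.
By the congruence subgroup theorem \cite{BMS,Mat}, the completion of $SL(r,F)$ with respect to the subgroups of finite index in $SL(r,\OO)$ is the $m$-fold cover of $SL(r,\A_f)$.
So $L^2(\Gamma\backslash X)$ is a space of automorphic functions on the $m$-fold cover, and we decompose it according to the characters of $\mu_m$.
The trivial character gives $L^2(\Gamma'\backslash X)$, and a character of order $n\ge2$ gives genuine functions on the $n$-fold cover.

Normalize the length so that $\lambda_0=\norm{\rho}^2$, taking all archimedean places together.
A unitary spherical representation with parameter $\nu+it$ has Laplace eigenvalue $\norm{\rho}^2-\norm{\nu}^2+\norm{t}^2$.
By Theorem \ref{thm:Main}, this is at least $(1-n^{-2})\lambda_0\ge\frac34\lambda_0$ on the genuine spectrum.

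The archimedean components of the theta representation of the double cover are spherical on $SL(r,\C)$, with parameter $\rho/2$.
A spherical vector in this representation is fixed by some $\Gamma$ of finite index, and has eigenvalue $\frac34\lambda_0$.

\section{The proof of Theorem \ref{thm:Kloos}}

\subsection{Matrix coefficients}
Let $R$ be the representation of $G_\infty$ on $L^2(\Gamma\backslash G_\infty,\kappa)$, and let $\varphi$ be the positive spherical function with parameter $\theta\rho_n$ at each archimedean place.
For $C$ in the closed positive chamber, Harish-Chandra's estimate is
\begin{equation}
\label{eq:HC}
\varphi(C^{-1})=\varphi(C)\ll\prod_i\Nm(C_i)^{\theta/n_{\alpha_i}-1+\varepsilon}.
\end{equation}
We claim that for a Sobolev norm $\mathcal{S}$ of sufficiently high order,
\begin{equation}
\label{eq:Decay}
\pair{R(g)\Phi,\Psi}\ll\varphi(g)\,\mathcal{S}(\Phi)\,\mathcal{S}(\Psi).
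\end{equation}

We follow Cowling, Haagerup and Howe \cite{CHH}.
By Theorems \ref{thm:Main} and \ref{thm:General}, each irreducible $\pi$ in the decomposition of $R$ is a subquotient of a principal series with real part $\preceq\theta\rho_n$.
So its $K$-finite matrix coefficients are $O(\varphi)$.
Let $h,h_0\in C_c(G_\infty)$ with $\abs{h}\le h_0$ and $h_0$ bi-$K$-invariant.
Integration against $\varphi$ is multiplicative on bi-$K$-invariant functions, so taking the supremum over $K$-finite vectors $x$, we have
\[ \norm{\pi(h)}=\sup_x\lim_{k\to\infty}\pair{\pi(h^**h)^kx,x}^{1/2k}\le\int h_0\varphi. \]
The same bound then holds for $R(h)$.
In particular, $\norm{R(h_1)R(g)R(h_2)}\ll\varphi(g)$ for fixed $h_1,h_2\in C_c(G_\infty)$.

For any Lie subgroup $B$ of $G_\infty$ and any $k$, a parametrix for a high power of an invariant elliptic operator gives $\eta_1,\eta_2\in C_c^k(B)$ and an element $\mathcal{D}$ of the enveloping algebra of $B$ such that
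\begin{equation}
\label{eq:Parametrix}
\Phi=R(\eta_1)R(\mathcal{D})\Phi+R(\eta_2)\Phi.
\end{equation}
Applying this to $\Phi$ and $\Psi$ with $B=G_\infty$ proves \eqref{eq:Decay}.

\subsection{The Poincar\'e series}
As in \cite{CPS}, we use a Poincar\'e series supported on the open Bruhat cell, so that only the long-element Kloosterman sums occur and their weight can be prescribed.
Let $\delta(t)=\prod_i\Nm(t_i)^2$ be the modular character, and fix $\eta\in C_c^\infty(U)$ with integral $1$.
Define
\[ h(u'tu)=\psi'(u')\,\delta(t)^{-1/2}f(t)\,\eta(u)\,\psi(C^{-1}uC), \]
with $h=0$ off the open cell, and set
\[ \Phi(g)=\sum_{\gamma\in\Gamma_{U'}\backslash\Gamma}\overline{\kappa(\gamma)}h(\gamma g),\qquad\mathcal{W}(\Phi)=\int_{\Gamma_U\backslash U}\Phi(u)\overline{\psi(u)}\,du. \]
Since $C$ lies in the closed positive chamber, the map $u\mapsto C^{-1}uC$ is non-expanding.
So $\Phi$ has fixed compact support modulo $\Gamma$, and its derivatives are bounded independently of $C$.
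Unfolding the integral and substituting $u\mapsto C^{-1}uC$ gives
\begin{equation}
\label{eq:Unfold}
\sum_c\frac{S_\kappa(\psi',\psi;c)}{\delta(c)^{1/2}}f(cC^{-1})=\delta(C)^{1/2}\,\mathcal{W}(R(C^{-1})\Phi).
\end{equation}

Now apply \eqref{eq:Parametrix} to $R(C^{-1})\Phi$, with $B$ the Borel subgroup containing $U'$.
Since $UB$ is open in $G_\infty$, each functional $\mathcal{W}\circ R(\eta_j)$ is the inner product with a fixed, compactly supported function $\Psi_j$ of class $C^k$.
Therefore
\[ \mathcal{W}(R(C^{-1})\Phi)=\pair{R(C^{-1})R(\Ad(C)\mathcal{D})\Phi,\Psi_1}+\pair{R(C^{-1})\Phi,\Psi_2}. \]
The operator $\Ad(C)$ is bounded on the Lie algebra of $B$, uniformly in $C$.
So for $k$ sufficiently large, \eqref{eq:Decay} shows that both terms are $\ll\varphi(C)$.
Together with \eqref{eq:HC} and \eqref{eq:Unfold}, this gives \eqref{eq:KloosGeneral}, and hence Theorem \ref{thm:Kloos}.

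\end{document}
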